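\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dd}{\mathrm d}
\newcommand{\pre}{\mathrm p}
\newcommand{\Aa}{\mathcal A}
\newcommand{\bt}{\mathbf t}
\newcommand{\st}{\mathsf t}
\newcommand{\gG}{\mathfrak g}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rf}{\mathrm{ref}}

\begin{document}
\title{Finite-time blow-up for the Oldroyd-B model in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
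\keywords{Oldroyd-B model, classical solutions, finite-time blow-up, H\"older regularity, laminates}
\subjclass[2020]{35Q35, 35B44, 76A10, 76D03}

\begin{abstract}
We study the incompressible Oldroyd-B system in the plane, with positive viscosity, no stress diffusion and no external force. We show that classical solutions with large data need not be global. We construct compactly supported initial data, with a H\"older continuous velocity gradient and a H\"older continuous, uniformly positive definite conformation tensor, for which the stress becomes unbounded in finite time. The data are smooth outside one point. At this point the strain reverses its sign infinitely many times, and each reversal converts small oscillations of the data into a large stress.
\end{abstract}
\maketitle

\section{Introduction}

\noindent A dilute polymer solution flows like a viscous liquid, while its molecules store and release elastic energy. The standard description of this coupling is the Oldroyd system
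\begin{equation}\label{general}
\left\{
\begin{aligned}
&\partial_t\tau+u\cdot\nabla\tau+a\tau+\tau\mathbb W-\mathbb W\tau+b(\mathbb D\tau+\tau\mathbb D)=\mu_2\mathbb D,\\
&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\pre=\mu_1\Div\tau,\qquad \Div u=0,\\
&(u,\tau)_{|t=0}=(u_0,\tau_0),
\end{aligned}\right.
\end{equation}
which we consider in $\RR^2$. Here $u$ is the velocity, $\tau$ is the symmetric elastic stress, and $\mathbb D$, $\mathbb W$ are the symmetric and skew parts of $\nabla u=(\partial_ju_i)_{ij}$. The value $b=0$ gives the corotational model. The Oldroyd-B model proper is the case $b=-1$, which is the exact closure of the Hookean dumbbell model. In this case the conformation tensor $\tau+\frac{\mu_2}2I$ is a covariance matrix, and physical data are those for which it is positive definite.

\smallskip\noindent
We recall what is known. Guillop\'e and Saut \cite{GS} constructed local strong solutions. Chemin and Masmoudi \cite{CM} developed the theory in critical Besov spaces, with global existence for small data and weak coupling. The restriction on the coupling was removed in \cite{ZFZ}. Continuation criteria are given in \cite{CM,LMZ,Pe}.

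\noindent H\"older spaces are a natural class of classical solutions. Constantin and Sun \cite{CS} proved global existence in this class for small data without inertia. Constantin \cite{Co} and Constantin and La \cite{CL} proved local existence and uniqueness with inertia. At the level of merely bounded stresses the problem is mildly ill-posed \cite{EM}.

\noindent For large data, Lions and Masmoudi \cite{LM} obtained global weak solutions when $b=0$. Stress diffusion restores global regularity in the plane \cite{CK}, see also \cite{ER}. De Anna and Paicu \cite{DP} proved that, when $b=\mu_2=0$, all finite energy data in $\dot B^{2/p-1}_{p,1}\times\dot B^{2/p}_{p,1}$, $2<p<\infty$, generate global classical solutions. They extended this to values of $|b|+\mu_2$ that are small in terms of the data. Whether large classical solutions of the Oldroyd-B model itself are global in dimension two is a basic question of the subject, see \cite{RT}. It is recorded as open in \cite{WZZ}, even without inertia.

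\smallskip\noindent
We give a negative answer in the H\"older class.

\begin{theorem}\label{main}
Let $b=-1$, let $\nu,\mu_1,\mu_2>0$ and $a\ge0$ be arbitrary, and let $\varepsilon_0>0$. There exist $\alpha\in(0,1)$, $T>0$ and compactly supported data
\[
u_0\in C^{1,\alpha}(\RR^2),\quad \Div u_0=0,\qquad \tau_0\in C^\alpha(\RR^2),\qquad \tau_0+\tfrac{\mu_2}2I\ge cI\quad(c>0),
\]
smooth outside the origin, with the following properties. System \eqref{general} has a unique solution in the class
\[
u\in L^\infty_{\rm loc}([0,T);C^{1,\alpha}\cap L^2),\qquad \tau\in L^\infty_{\rm loc}([0,T);C^{\alpha}\cap L^2),
\]
and along a sequence $t_k\uparrow T$
\[
|\tau(t_k,0)|\ge (T-t_k)^{-1+\varepsilon_0}.
\]
Furthermore $\int_0^T|\nabla u(t,0)|\,\dd t=\infty$.
\end{theorem}

\begin{remark}
The data belong to $\dot B^{2/p-1}_{p,1}\times\dot B^{2/p}_{p,1}$ for $p>2/\alpha$. Hence the large data theorem of \cite{DP} does not extend to the Oldroyd-B model. The map $\tau\mapsto-\cof\tau$ transfers Theorem \ref{main} to the case $b=1$. Our exponent $\alpha$ is very small. The case of $C^\infty$ data is not settled here, nor is the corotational model with $\mu_2>0$.
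\end{remark}

\subsection{Physical aspects of the mechanism}
Let the strain along a trajectory be $\dot s(t)\diag(1,-1)$. On short times the conformation tensor is then close to $\diag(e^{2s},e^{-2s})$. Stress patterns of size $m$, placed on $K$ scales around the origin, generate a strain of size $Km$ there. This strain stretches the patterns further inside, and one obtains an accelerating cascade.

Positivity obstructs this scenario. The uniform part of the tensor is stretched as much as the patterns, and it resists their motion. The patterns must therefore dominate the uniform part, whereas H\"older data have a contrast $O(|x|^\alpha)$ at the scale $|x|$. We let the flow create the missing contrast.
\begin{itemize}
\item When the strain reverses, the stretched polymers are compressed along their axis. A small tilt, acquired at the time of reversal, grows until it produces a large transverse stress.
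\item A first reversal turns a small oscillation of the data into a fine zigzag structure, whose mean stress is large and uniform.
\item At the next reversal, a modulation of this structure tilts the polymers again. This creates the patterns of a new cascade, whose last layers reverse the strain once more.
\end{itemize}

Several ingredients come from earlier work. The summation of strains over many scales is the mechanism of Kiselev and \v Sver\'ak \cite{KS} and of Elgindi \cite{El}. Blow-up through infinitely many separated layers is due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Adding localized waves to an exact parent solution, and then correcting the sum, is also the scheme of the recent blow-up results for the Euler equations (OpenAI's construction, presented in \cite{Zh}, and \cite{ABC}). Iterated laminates are classical in homogenization \cite{FM}. Amplifying a perturbation by stretching and unstretching is familiar in smooth dynamics \cite{Tu}. Our stability estimate follows the Lagrangian viewpoint of \cite{Co}.

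\smallskip\noindent
Section \ref{sec:tools} collects the analytic tools. Section \ref{sec:tensor} studies the conformation tensor of a laminated material along one trajectory. In Section \ref{sec:avg} we solve the averaged problem that describes one cascade, and in Section \ref{sec:real} we turn it into an exact solution. Section \ref{sec:end} iterates this step and proves Theorem \ref{main}.

\section{Functional setting and tools of harmonic analysis}\label{sec:tools}

\noindent After rescaling, the conformation tensor $\sigma$ and the velocity satisfy
\begin{equation}\label{OB}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pre=\Div\sigma,\quad\Div u=0,\quad
(\partial_t+u\cdot\nabla)\sigma=\nabla u\,\sigma+\sigma\nabla u^T-a(\sigma-I).
\end{equation}
We work on the time interval $[-T,0]$, with blow-up at $t=0$. Data $(u_0,\sigma_0-I)\in H^\infty$ give a unique smooth solution, which persists as long as $\int(\|\nabla u\|_\infty+\|\sigma\|_\infty)\dd t$ is finite \cite{CM}. A field is called \emph{symmetric} if it is equivariant under both reflections $x_i\mapsto-x_i$. We write $J=\diag(1,-1)$, $(v_1,v_2)^\perp=(-v_2,v_1)$ and $\av x=1+|x|$.

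Given $d\in(0,1)$, we set
\[
\rho=\rho(x,x')=\frac{|x-x'|}{|x|+d},\qquad [f]_\beta(x)=\sup_{0<\rho\le1/2}\rho^{-\beta}|f(x)-f(x')|.
\]
We denote by $v=\mathcal S\sigma$ the solution of $-\Delta v+\nabla\pre=\Div\sigma$, $\Div v=0$, with $v(0)=0$ and $\nabla v\to0$ at infinity. In polar coordinates, let
\[
\mathcal K(y):\sigma=\frac{(\sigma_{11}-\sigma_{22})\cos4\theta+2\sigma_{12}\sin4\theta}{4\pi|y|^2}.
\]

\begin{lemma}\label{stokes}
Let $0<\beta\le\frac12$. Let $w>0$ satisfy $w(r')\le C\max(r/r',r'/r)^{1/2}w(r)$ and $\int_1^\infty w\,\dd r/r<\infty$. If $\sigma$ is symmetric and $[\sigma]_\beta\le w(|x|+d)$, then $v=\mathcal S\sigma$ satisfies $[\nabla v]_\beta\le C_\beta w$ and
\begin{equation}\label{centre}
\Big|\nabla v(x)-J\int_{|y|\ge|x|+d}\mathcal K:\sigma\,\dd y\Big|\le C_\beta w+C|\sigma(x)-\sigma(\infty)|.
\end{equation}
The integral and the last term in \eqref{centre} are bounded by $C\int_{|x|+d}^\infty w\,\dd r/r$. If $[\sigma]_{1/2}\le M\av x^{-1/2}$ and $|\sigma-\sigma(\infty)|\le m$, then $|\nabla v|\le Cm\log(2+M/(md))$.
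\end{lemma}
\begin{proof}
The gradient $\nabla v$ is a constant coefficient combination of $\sigma-\sigma(\infty)$ and of singular integrals, whose kernels are smooth, homogeneous of degree $-2$ and of mean zero on circles. The symbol of $\partial_1v_1$ is $\frac18\{(\sigma_{11}-\sigma_{22})(\cos4\theta-1)+2\sigma_{12}\sin4\theta\}$, so its kernel is $\mathcal K$. Put $r=|x|+d$, subtract $\sigma(x)$ and split the plane into dyadic annuli of radius $r'$. For $r'\sim r$ we use the Schauder estimate. Annuli with $r'\ll r$ gain a factor $(r'/r)^2$. For $r'\gg r$, freezing the kernel at $x=0$ costs a factor $r/r'$, and a difference of two kernels gains a factor $\rho r/r'$. These gains are summable against $w$. The frozen integrals form a multiple of $J$, by symmetry. The remaining bounds follow by summing the oscillation of $\sigma$ over the annuli. For the last one, use $m$ on a logarithmic number of annuli around $x$ and $M$ on the others.
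\end{proof}

Fix $\psi\in C_c^\infty(1,e^2)$ with $\int\psi(h)^2\dd h/h=4\pi$, and put $\varphi=\log|x_1/x_2|$. Consider the stress $A(\varphi)^2\psi(|x_1x_2|)^2e_1\otimes e_1$, pulled back by the stretching $\diag(e^\zeta,e^{-\zeta})$. In the coordinates $(\varphi,h=|x_1x_2|)$ we have $\dd x=\frac12\dd h\,\dd\varphi$, $|x|^2=2h\cosh\varphi$ and $\cos4\theta=1-2\sech^2\varphi$. Hence the integral of this stress against $\mathcal K$ is
\[
\mathcal G_A(\zeta)=e^{-2\zeta}\int_\RR A(\varphi+2\zeta)^2\sech''\varphi\,\dd\varphi .
\]

\begin{lemma}\label{patterns}
Let $\mathcal F\subset C_0(\RR)$ be compact and $\varepsilon>0$. There is a continuous map $\mathsf f\mapsto A_{\mathsf f}$ from $\mathcal F$ into a bounded set of $C^1$ functions with a common compact support, such that
\[
|\mathcal G_{A_{\mathsf f}}(\zeta)-e^{-2\zeta}\mathsf f(\zeta)|\le\varepsilon e^{-2\zeta}\qquad\text{for all }\zeta\in\RR .
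\]
\end{lemma}
\begin{proof}
The Fourier transform of $\sech''$ vanishes only at $0$. A finite measure that annihilates all its translates is therefore zero, and the functions $k*\sech''$, $k\in C_c^\infty$, are dense in $C_0$. A finite partition of unity on $\mathcal F$ gives a continuous choice $k_{\mathsf f}$ with error $\varepsilon/2$. Put $A_{\mathsf f}^2=k_{\mathsf f}+K\chi(\cdot/D)^2$, where $K>2\sup|k_{\mathsf f}|$ and $\chi$ is a cut-off equal to $1$ near $0$. For large $D$ the square root is smooth, and the added term contributes $O(K/D^2)$.
\end{proof}

The next lemma corrects an approximate solution. The loss is exponential in the Lipschitz norm only, and the higher norms enter with a small power. We set
\[
\mathcal N(u,\sigma)=2+\sup_t\big(\|u\|_{C^{1,1/2}}+\|\sigma\|_{C^{1/2}}\big)+\|\nabla u\|_{C^{1/4}_tL^\infty_x}.
\]

\begin{lemma}\label{stability}
Let $12\le p<\infty$ and $T\le1$. Let $(u,\sigma-I)$ be of class $H^\infty$ and solve \eqref{OB} on $[-T,0]$ with an additional force $\Div\mathcal R$, where $\|\mathcal R\|_{L^p_{t,x}}\le1$. Assume that
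\[
\|\nabla u\|_\infty+\|\sigma\|_\infty\le\Aa(t),\quad 0\le\Aa'\le\Aa^2,\quad\Aa\ge a+1/T,\quad T(1+\|u\|_\infty)^2\le\Theta .
\]
Put $\mathcal E=\exp(C_{p,\Theta}\int_{-T}^0\Aa)$ and $\mathfrak d=\mathcal E\,\mathcal N(u,\sigma)^{C/p}\|\mathcal R\|_{L^p}^{1/2}$, with $C$ absolute. If $\mathfrak d\le\frac14$, the exact solution with the same data is smooth on $[-T,0]$, and its norm $\mathcal N$ is at most $(\mathcal E\mathcal N(u,\sigma))^C$. Along trajectories with the same initial point, the values of $u$, $\nabla u$ and $\sigma$ for the two solutions differ by at most $\mathfrak d$.
\end{lemma}
\begin{proof}
Let $Y$ send each approximate trajectory to the exact one. Denote by $\tilde u,\tilde L,\tilde\sigma,\tilde\pre$ the exact velocity, velocity gradient, tensor and pressure, composed with $Y$. Put $L=\nabla u$, $G=\nabla Y-I$, $V=\tilde u-u$ and $D_t=\partial_t+u\cdot\nabla$. We work on the largest interval on which $|\tilde L|+|\tilde\sigma|\le2\Aa$, $|V|\le1$ and $|G|\le\frac12$. The chain rule and the Piola identity give
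\begin{gather*}
\tilde L-L=\nabla V-\tilde LG,\qquad D_tG=\nabla V-GL,\qquad \Div V=\operatorname{tr}(\tilde LG)=-\Div\big((\cof G)^T\tilde u\big),\\
D_tV-\Delta V+\nabla(\tilde\pre-\pre)=\Div\big(\tilde\sigma-\sigma-\tilde LG+(\tilde L+\tilde\sigma-\tilde\pre I)\cof G-\mathcal R\big).
\end{gather*}
Since $Y$ is bi-Lipschitz, $\|\tilde\pre\|_{BMO}\le C_\Theta\Aa$. Since $\Div\cof G=0$, the tensor $\nabla\Delta^{-1}\Div(\tilde\pre\cof G)$ is a commutator of $\tilde\pre$ with Riesz transforms, applied to $\cof G$. By \cite{CRW}, its $L^p$ norm is at most $C_p\|\tilde\pre\|_{BMO}\|G\|_p$.

Put $y=\|G\|_p+\|\tilde\sigma-\sigma\|_p/\Aa$. The two formulas for $\Div V$ control the gradient part of $V$ and its derivative. For the solenoidal part we use the $L^p$ maximal regularity of the heat equation, and we absorb $V\otimes u$ with the weight $\exp(-C_p\|u\|_\infty^2t)$. This yields
\[
m(t):=\|(V,\nabla V)\|_{L^p([-T,t]\times\RR^2)}\le C_{p,\Theta}\big(\|\mathcal R\|_p+\|\Aa y\|_{L^p(-T,t)}\big),\qquad y'\le C\Aa y+C\|\nabla V\|_p .
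\]
Consider an interval on which $\int\Aa$ is a small constant. There $\Aa$ at most doubles, and the two inequalities show that $\|\mathcal R\|_p+\|\Aa y\|_{L^p(-T,t)}+\Aa^{1-1/p}y$ grows by a bounded factor. Iterating, we get $m+\sup\Aa^{1-1/p}y\le\mathcal E\|\mathcal R\|_p$.

The H\"older estimates for the heat and transport equations, with Gronwall's lemma, give the bound on $\mathcal N$. Hence $V$, $G$, $\tilde L-L$ and $\tilde\sigma-\sigma$ are bounded in $C^{1/4}_{t,x}$ by $(\mathcal E\mathcal N)^C$. Interpolating with their $L^p$ bounds, and enlarging $C_{p,\Theta}$, we find that they are at most $\mathfrak d$. Thus the interval is $[-T,0]$.
\end{proof}

\section{A-priori estimates for a laminated conformation tensor}\label{sec:tensor}

\subsection{Parameters}
The construction depends on parameters that we choose in the order
\[
q,\quad\beta,\quad\delta,\quad C_1,\quad B,\quad\Lambda,\quad\kappa,\quad P,\quad S_1 .
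\]
Each of $\beta,\delta,\kappa$ is small, and each of the others is large, in terms of the preceding ones. In Sections \ref{sec:tensor} and \ref{sec:avg}, constants $C$ in exponents are absolute. Multiplicative constants $C,c$ may depend on $a,q,\beta$, and $C_B$ may also depend on $\delta,C_1,B$. We put $S_{n+1}=S_n^q$, $T=B/S_1$ and
\[
2\xi=\Big(1-\frac3{2q}\Big)\frac{q+1}{q-1},\qquad\frac1\xi=2-\frac43\gamma .
\]
Thus $\gamma\sim1/q$ and $0<(q-1)(2\xi-1)<\frac12$.

Until the end of Section \ref{sec:real} we fix $n\ge1$ and write
\[
S=S_n,\quad S_-=S^{1/q},\quad S_+=S^q,\quad t_*=-B/S,\quad t_\flat=-S^{-1/\sqrt q},
\]
except that $t_\flat=t_*=-T$ when $n=1$. We call $t_*$ the turning time. We use the majorant
\[
\Aa(t)=\Aa_n(t)=\frac{20}{|t|+1/S_+}+C_B\sum_{k\le n+1}\frac{S_k}{(1+S_k|t|)^2}.
\]
It satisfies $0\le\Aa'\le\Aa^2$, $\int_{-T}^0\Aa\le30\log S_+$ and $\int_{-T}^{t_\flat}\Aa\le30q^{-1/2}\log S$.

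For a symmetric solution we have $\nabla u(t,0)=\omega(t)J$. Let $s$ be a primitive of $\omega$, and write
\[
E=\diag(e^s,e^{-s}),\qquad\sigma_\circ(t)=\sigma(t,0)=E\Sigma E,\qquad s_*=s(t_*).
\]
Let $s^\star$ be piecewise affine in $\log|t|$, with the value $(-1)^{n-k+1}\frac12(1-\frac3{2q})\log S_k$ at $|t|=1/S_k$, and constant for $|t|\ge1/S_1$. Its slopes are $\pm\xi$.

\begin{definition}\label{adm}
The history at the origin is \emph{$n$-admissible} if the following holds.
\begin{itemize}
\item[(H1)] $|\omega|\le\Aa/2$, $\frac12I\le\Sigma\le2I$, and $|s-s^\star|\le q^{-3}\log(1/|t|)$ for $t\le t_*$.
\item[(H2)] $|\omega-S|\le S/4$ for $t\ge t_*$. If $n\ge2$, then $|\omega|\le2S$ on $[t_*-1/S,t_*]$, and $-\omega\ge10^{-2}Se^{-(2-\gamma)(s-s_*)}$ on $[t_\flat,t_*-1/S]$.
\end{itemize}
\end{definition}

\noindent We assume this from now on. In particular
\begin{equation}\label{soft}
e^{2|s|}\le|t|^{-1+1/q}\ \ (t\le t_*),\qquad\int_{-T}^0e^{2|s|}\dd t\le CT^{1/q},\qquad\eta:=\delta Se^{2s_*}=S_-^{3/2+O(1/q)} .
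\end{equation}

\subsection{The laminated material}
Fix smooth even functions $m,h$ on the circle $[-\pi,\pi]$. We require that $0\le m\le1$, that $m=1$ near $\pm\pi/2$, and that $m$ is supported in $\pi/4<|y_2|<3\pi/4$. The function $h$ has mean zero and equals $1$ on the support of $m$. Given a small number $\vartheta$, we equip the torus of phases $y=(y_1,y_2,y_3)$ with the probability measure of density $1+\theta h(y_2)$, where $\theta=\vartheta\cos y_1$. We denote by $\av\cdot_i$ the conditional mean given $y_1,\dots,y_i$, so that $\av\cdot_0$ is the full mean. We set $[\cdot]_i=\av\cdot_i-\av\cdot_{i-1}$. The directions of the three laminations are
\[
\st_1=E(t_*)^{-1}(1,1),\qquad\st_2=e_2,\qquad\st_3=(\operatorname{sgn}(y_2)\sin\varepsilon,\cos\varepsilon).
\]
Here $\varepsilon=\exp(-2\max_{t\le t_\flat}s)=S_-^{-1+O(1/q)}$ if $n\ge2$, and $\varepsilon=1/S_-$ if $n=1$.

Given a trace-free matrix $L(t)$, the unknowns $F_0(t)$, $g_i(t,y_1,\dots,y_i)$ and $\sigma(t,y)$ solve
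\begin{equation}\label{lam}
\left\{\begin{aligned}
&\dot F_0=LF_0,\qquad F_i=F_{i-1}(I+g_i\,\st_i\otimes\st_i^\perp),\qquad\bt_i=F_{i-1}\st_i,\\
&\dot g_i=-|\bt_i|^{-4}\,\bt_i\cdot[\sigma]_i\bt_i^\perp,\qquad\Gamma_i=\dot g_i\,\bt_i\otimes\bt_i^\perp,\\
&\dot\sigma=\hat L\sigma+\sigma\hat L^T-a(\sigma-I),\qquad\hat L=L+\Gamma_1+\Gamma_2+\Gamma_3 .
\end{aligned}\right.
\end{equation}
The second line says that the total shear stress is constant across each lamination. Note that $\dot F_i=(L+\Gamma_1+\dots+\Gamma_i)F_i$. We put $\Pi=F_1^{-1}\sigma F_1^{-T}$.

The variables $Z=(\sigma/\Aa,(\bt_i/|\bt_i|)_i)$ solve a closed polynomial system. Hence, while $|L|+|\sigma|\le2\Aa$, the difference of two solutions satisfies
\begin{equation}\label{crude}
|\Delta\dot Z|\le C\Aa(|\Delta Z|+|\Delta\vartheta|)+C|\Delta L|
\end{equation}
in the supremum norm in $y$, with $C$ absolute.

For $n\ge2$ we define a \emph{reference solution}, depending on a cut-off parameter $\mathsf c\in[0,1]$. We take $L=\omega J$, $F_0=E$, $\vartheta=0$, and
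\[
g_i(-T)=0,\qquad\sigma(-T)=(1+\epsilon\,\mathsf c\,m(y_2)\cos y_3)\,\sigma_\circ(-T).
\]
By mirror symmetry, $\av{\sigma_{12}}_2$ is odd in $y_2$. Its mean therefore vanishes for every $\theta$. So the same functions solve \eqref{lam} for every $\vartheta$ if $\Gamma_1$ is suppressed, and
\begin{equation}\label{affine}
\av{\sigma^\rf}_1\ \text{is diagonal and affine in }\theta,\qquad\av{\sigma^\rf}_0\ \text{does not depend on }\vartheta .
\end{equation}

The first reversal amplifies the oscillation in $y_3$.

\begin{lemma}\label{first}
Let $n\ge2$. There is $\epsilon\le S_-^{-1/5}$ such that $|\sigma^\rf|\le C|t|^{-1+1/q}$ on $[-T,t_\flat]$ and, at time $t_\flat$,
\begin{equation}\label{state}
|\Pi|+g_2^2+g_3^2\le C\eta,\qquad|\varepsilon g_2|\le\tfrac1{10},\qquad\av\Pi_1=\eta(1+\theta)\,e_2\otimes e_2+O(1)\ \ \text{if }\mathsf c=1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\epsilon\le S_-^{-1/5}$ and $\gG(t)=1+\epsilon\varepsilon\int_{-T}^te^{6s}$. Since $\varepsilon e^{2s}\le1$, \eqref{soft} gives $\varepsilon\gG\le\varepsilon+\epsilon$. We first check that
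\begin{equation}\label{gsoft}
\gG^2e^{-2s}\le C|t|^{-1+1/q}\qquad(t\le t_\flat).
\end{equation}
We use (H1) on three ranges. For $|t|\ge S_-^{-1/3}$ we have $\gG\le2$. For $S_-^{-1}\le|t|\le S_-^{-1/3}$ we have $e^{2s}=|t|^{-1}S_-^{O(1/q)}$ and $\gG\le1+\epsilon|t|^{-1}S_-^{O(1/q)}$. For $|t|\le S_-^{-1}$ we have $\gG\le S_-^{4/5+O(1/q)}$ and $|t|e^{-2s}=S_-^{-2+O(q^{-1/2})}$. Each case gives \eqref{gsoft}. Moreover $\gG(t_\flat)=1+\epsilon S_-^{1+O(1/q)}$.

Write $\mathsf P=F_2^{-1}\sigma F_2^{-T}$ in the orthonormal basis $(\st,\mathsf k)=(\st_3,\st_3^\perp)$. We bootstrap the bounds
\[
|g_2|\le1+\epsilon\gG,\qquad|\mathsf P_{tk}|\le C\gG,\qquad|\mathsf P_{tt}|\le C\gG^2 .
\]
They imply $|\sigma|\le C(e^{2s}+\gG^2e^{-2s})$, $|\bt_3|^2\sim e^{-2s}$, and
\[
\bt_3\cdot F_2\mathsf k=\mp\tfrac12\sin(2\varepsilon)e^{2s}+O\big((1+\epsilon\gG)e^{-2s}\big).
\]
System \eqref{lam} gives
\begin{gather*}
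\dot{\mathsf P}_{kk}=-a\mathsf P_{kk}+a|\bt_3|^2,\qquad\dot{\mathsf P}_{tk}=\dot g_3\mathsf P_{kk}-a\mathsf P_{tk}-a\,\bt_3\cdot F_2\mathsf k,\\
\dot g_3=-\frac{[\mathsf P_{tk}]_3}{|\bt_3|^2}-[\mathsf P_{kk}]_3\frac{\bt_3\cdot F_2\mathsf k}{|\bt_3|^4},\qquad\dot g_2=e^{2s}\av{\sigma_{12}}_2 .
\end{gather*}
The source terms do not depend on $y_3$. Hence $\mathsf P_{kk}\sim1$, and $[\mathsf P_{kk}]_3$ is $\epsilon\,\mathsf c\,m\cos y_3$ times a factor of size one. The main part of $\dot g_3$ is then $\pm\epsilon\varepsilon e^{6s}\mathsf c\,m\cos y_3$, up to a positive factor of size one. The rest is $O(e^{2s}\gG)$. Integrating with \eqref{soft}, we obtain $\int|\dot g_3|\le C\gG$ and
\[
[\mathsf P_{tk}]_3=c'(\gG-1)\,\mathsf c\,m\cos y_3+O\big((T^{1/q}+\epsilon)\gG\big),\qquad|c'|\sim1 .
\]
Since $\av{\dot g_3}_2=0$, we also have $\av{\mathsf P_{tk}}_2=O(1+\epsilon\gG)$. Therefore
\[
|\av{\sigma_{12}}_2|\le C\big(|\av{\mathsf P_{tk}}_2|+\varepsilon\gG^2+|g_2|\big)\le C(1+\epsilon\gG),
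\]
and $|g_2|\le CT^{1/q}(1+\epsilon\gG)$. Finally $\frac{\dd}{\dd t}\det\sigma=a\operatorname{tr}\sigma-2a\det\sigma$ gives $\det\mathsf P\sim1$, so that $\mathsf P_{tt}\sim1+\mathsf P_{tk}^2$. Every feedback term carries a small factor $T^{1/q}$ or $\epsilon$, and the bootstrap closes.

It follows that $\Pi_{11}=O(1)$ and $\Pi_{22}=\mathsf P_{tt}+O(\gG+\epsilon\gG^2)$. Where $m=0$ we have $\Pi=O(1)$. For $\mathsf c=1$ and large $\gG$ we get $\av{\Pi_{22}}_0\sim\gG^2$. At $t_\flat$, this mean is $O(1)$ for $\epsilon=0$, and it exceeds $\eta$ for $\epsilon=S_-^{-1/5}$. We choose $\epsilon$ so that it equals $\eta$. Since $h=1$ on the support of $m$, \eqref{state} follows.
\end{proof}

\noindent For $n=1$ we simply take $g_i=0$ and $\Pi=I+\mathsf c\,\eta\,\av m_0^{-1}m(y_2)\,e_2\otimes e_2$ at time $t_\flat$, the mean being taken with $\vartheta=0$. Then \eqref{affine} and \eqref{state} hold as well.

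From now on we solve \eqref{lam}, forward and backward in time, with $F_0=E$, $g_1=0$ and the reference values of $(g_2,g_3,\sigma)$ at time $t_\flat$. We take $\mathsf c=1$ whenever $\vartheta\ne0$. On $[t_\flat,t_*]$ we put $\lambda=e^{s-s_*}$. We put $r=S$ on $[t_*-1/S,t_*]$ and $r=-\omega$ before. By (H2), for $k>0$,
\begin{equation}\label{rlambda}
S\lambda^{-2}\le Cr\lambda^{-\gamma},\qquad\int_{t_\flat}^tr\lambda^{-k}\le C_k\lambda(t)^{-k}.
\end{equation}

\begin{lemma}\label{before}
Let $\|L\|=\sup r^{-1}\lambda^{2+\gamma/2}|L-\omega J|$. There is $c_0=c_0(q)>0$ with the following property. For complex $L,\vartheta$ with $\|L\|,|\vartheta|\le c_0$, the solution exists on $[t_\flat,t_*]$, is holomorphic in $(L,\vartheta)$, and satisfies
\[
|\sigma|\le C\delta S\lambda^{-2},\qquad|\av\sigma_0-\av{\sigma^\rf}_0|\le C\delta r\lambda^{-2-3\gamma/2},\qquad\Pi=\Pi(t_\flat)+O(1),
\]
as well as $|F_0E^{-1}-I|\le Cc_0$ and $|g_1|\le C\delta$. If $L$ is real and $\|L\|\le C\delta$, then $\partial_\vartheta g_1(t_*)|_{\vartheta=0}=-W\cos y_1$ with $W\ge-C\delta^2$.
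\end{lemma}
\begin{proof}
We read $|\bt|^2$ as $\bt\cdot\bt$, and we bootstrap $|\Gamma_1|\le c_0r\lambda^{-2-\gamma/2}$. Write $F_1=(I+\Xi)E$, so that
\[
\dot\Xi=\omega(J\Xi-\Xi J)+(L-\omega J+\Gamma_1)(I+\Xi).
\]
The integrating factors of the four entries are $1$ and $\lambda^{\pm2}$. By \eqref{rlambda}, $|\Xi|\le Cc_0\lambda^{-2-\gamma/2}$. The same holds for $F_0E^{-1}-I$.

Consequently $|\bt_2|\sim|\bt_3|\sim e^{-s}$. Consider the equations for $(\Pi,g_2,g_3)$. The terms containing $\dot g_2$ and $\dot g_3$, together with their derivatives in the unknowns and in $\Xi$, are $O(S_-^Ce^{2s})$. Their time integral is negligible, because $e^{2s}\le S^{-1/(2\sqrt q)}$ on this interval. The remaining terms are $-a\Pi+aF_1^{-1}F_1^{-T}$, where $\eta|t_\flat|\le1$ and $\int e^{-2s}\le1$. We obtain
\[
\Pi=\Pi(t_\flat)+O(1),\qquad|\Pi-\Pi^\rf|\le C\sup_{t'\le t}|\Xi| .
\]
Since $\eta e^{-2s}=\delta S\lambda^{-2}$, this gives
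\[
\av\sigma_1=\av{\sigma^\rf}_1+O\big(\delta S\lambda^{-2}\sup_{t'\le t}|\Xi|\big).
\]
The first term is diagonal, and the direction of $\bt_1\approx(\lambda,\lambda^{-1})$ is $e_1+O(\lambda^{-2})$. Hence $|\Gamma_1|\le C\delta S\lambda^{-4}\le C\delta r\lambda^{-2-\gamma}$. This closes the bootstrap and proves the stated bounds.

If $\|L\|\le C\delta$, then $|\Xi|\le C\delta\lambda^{-2}$, and
\[
\dot g_1=-\theta\,\delta S\lambda^{-2}(\lambda^2+\lambda^{-2})^{-2}+O(\delta^2S\lambda^{-6}).
\]
The linearization at $\vartheta=0$ is proportional to $\cos y_1$. Cauchy's estimate in $\vartheta$ gives the last claim.
\end{proof}

\noindent The shift $y_1\mapsto y_1+\pi$ shows that all full means are even in $\vartheta$. Cauchy's estimates turn the bounds of Lemma \ref{before} into Lipschitz bounds in $(L,\vartheta)$, and into Lipschitz bounds in $(L,\vartheta^2)$ for full means. The solution at time $t$ depends only on the past of $L$.

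\section{Solutions of the averaged problem}\label{sec:avg}

\noindent In this section we couple \eqref{lam}, with $\mathsf c=1$, to the Stokes system. We look for a symmetric velocity $\omega Jx+v$. Its flow is normalized by $X(t_\flat,z)=E(t_\flat)z$. For each label $z$ in the first quadrant we solve \eqref{lam} with $L=\omega J+\nabla v(t,X(t,z))$ and with a number $\vartheta(z)$. We extend the mean stress $\bar\sigma(t,X(t,z))=\av\sigma_0$ by symmetry. We want $v=\mathcal S\bar\sigma$.

\subsection{The target strain}
Let $\chi_0,\chi_1,\chi_2$ be continuous and piecewise affine on $[0,\infty)$, and zero after their last node:
\begin{itemize}
\item $\chi_0$ has the values $\frac23,\frac23,0$ at $0,\,3\xi-1,\,1$, so that $\int\chi_0=\xi$;
\item $\chi_1$ has the values $1,1,3,3,0$ at $0,\,B,\,B+1,\,4B,\,5B$;
\item $\chi_2$ has the values $2,2,0$ at $0,\,3B,\,4B$.
\end{itemize}
Define $R_1$ by $Se^{R_1}=S_+/(5B)$, and put
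\[
f(R,t)=\begin{cases}Se^R\chi_0(Se^R|t|),&0<R\le R_1,\\ \Lambda^{-1}S_+\chi_1(S_+|t|),&R_1<R\le R_1+\Lambda,\\-\Lambda^{-1}S_+\chi_2(S_+|t|),&R_1+\Lambda<R\le R_1+2\Lambda,\end{cases}
\qquad\Omega(R,t)=\int_{-\infty}^Rf\,\dd R',
\]
with $f=0$ for other values of $R$. The range $R\le R_1$ accelerates the flow, and the range $R>R_1$ reverses it. We take $d=e^{-(R_1+2\Lambda)/\kappa}$. The \emph{depth} of a point is $R(x)=-\kappa\log(|x|+d)$, and $\bar R$ is the truncation of $R$ to $[0,R_1]$. For $t\ge t_*$ we set
\[
r=S+\frac1{|t|+e^{-\bar R}/S},\qquad\zeta=\int_t^0\big(\omega+\Omega(\bar R,t')\big)\dd t',\qquad\lambda_*=e^{\zeta(R,t_*)},\qquad\lambda=\lambda_*e^{-\zeta}.
\]
For $t<t_*$ we keep the previous meaning of $r$ and $\lambda$. A direct integration gives
\[
\zeta=\xi\log\big(1+e^{\bar R}\min(S|t|,1)\big)+\int_t^0\omega+O(1),\qquad|\partial_R\zeta|\le1,\qquad r\sim\omega+\Omega(\bar R,t).
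\]
Hence, for $t\ge t_*$,
\begin{equation}\label{model}
Se^{\bar R}\le Cre^{\zeta/\xi},\qquad S\lambda^{1/\xi}\le C_Br,\qquad\lambda_*\ge ce^{B/2+\xi\bar R},\qquad\lambda_*^{4\gamma/3}\le S^{1/2},
\end{equation}
and for $k>0$ and $R\le R_1$,
\begin{equation}\label{sum}
\int_{-\infty}^Rre^{-k\zeta}e^{\min(R',0)}\dd R'\le C_k\,r(R,t).
\end{equation}
Our weights are
\[
\hat w=C_1\kappa\lambda_*^{-\gamma}e^{\min(R,0)},\qquad w=\hat w\,r\lambda^{\gamma}\ \ (t\ge t_*),\qquad w=\hat w\,r\lambda^{-2-\gamma}\ \ (t_\flat\le t<t_*),
\]
and
\[
w_0(t)=S^{-3/4}\exp\int_t^{t_\flat}\big(K_0\Aa+K_1|t'|^{-1+1/q}\log S\big)\dd t',\qquad M(t)=S_+^{K_0}\exp\Big(K_0\Big|\int_{t_\flat}^t\Aa\Big|\Big).
\]
Here $K_0$ is a large absolute constant and $K_1=K_0^2q/\kappa$. For large $q$ and $S_1$ we have $w_0\le S^{-2/3}$ and $M\le S_+^C$.

Let $\mathcal V$ be the set of symmetric divergence-free fields $v$ such that $\nabla v$ is continuous, tends to $0$ at infinity, and satisfies:
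\begin{itemize}
\item[(V1)] $[\nabla v]_\beta\le w$ for $t\ge t_\flat$;
\item[(V2)] $|\nabla v-\Omega(R(x),t)J|\le\delta r$ for $t\ge t_*$, and $|\nabla v|\le\delta r\lambda^{-2-\gamma}$ for $t_\flat\le t<t_*$;
\item[(V3)] $|\nabla v|\le w_0$ for $t<t_\flat$;
\item[(V4)] $[\nabla v]_{1/2}\le M(t)\av x^{-1/2}$.
\end{itemize}
This set is convex, and closed under locally uniform convergence of $\nabla v$. It contains the field with stream function $x_1x_2\tilde\Omega$, where $\tilde\Omega$ is a smoothing of $\Omega(R(x),t)$ at the scale $|x|+d$.

\begin{prop}\label{averaged}
There are $v\in\mathcal V$ and a function $\vartheta$ such that $v=\mathcal S\bar\sigma$. The function $\vartheta$ is small, has Lipschitz norm at most $S_+^{C/\kappa}$, and is supported where $S_+^{-C/\kappa}\le z_1,z_2\le S_+^C$. Along all trajectories $|\sigma|\le\Aa$, and $|\sigma-\sigma^\rf|\le w_0$ for $t\le t_\flat$. These two bounds also hold for any $\mathsf c$ if $\vartheta=0$.
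\end{prop}

\noindent Given $v\in\mathcal V$, we will choose $\vartheta$ and show that $\mathcal S\bar\sigma\in\mathcal V$.

\subsection{The trajectories}
We write $o$ for any exponent of size at most $C_q(\beta+\delta+\kappa)$. We may assume $|o|\le q^{-5}$. The weights at earlier times are always evaluated at the present depth of the particle. We denote by $\Delta$ the difference between two particles whose present positions have relative distance $\rho\le\frac12$.

By (V2), the depth of a particle moves at a speed $O(\kappa r)$. The relative distance of two particles changes at a logarithmic rate $O(r)$. Moreover, the off-diagonal entries of $\nabla v$ vanish on the axes. Hence (V1) gives, for $t_\flat\le t'\le t$,
\begin{equation}\label{history}
|L_{12}(t')|+|L_{21}(t')|+\rho^{-\beta}|\Delta L(t')|\le Cw(t')\exp\Big(o\int_{t'}^tr\Big).
\end{equation}
Here $\int r$ is comparable, up to a constant term, to the total variation of $\log\lambda$. In the norm of Lemma \ref{before} we thus have $\|L\|\le C\delta$ and $\|\Delta L\|\le C\rho^\beta\hat w\lambda(t)^o$.

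One region needs a comment. At depths $R>R_1$ and times $S_+|t|\le5B$, the strain contains the additional term $\Omega(R)-\Omega(R_1)$, whose time integral is $O(B)$. For particles in this region, the constants below become $C_B$. At such times $\lambda\ge S$. In each estimate the constant is therefore absorbed by $\lambda^o$, or it multiplies a spare factor $\kappa$ or $1/\Lambda$.

For $t\ge t_*$ we factorize
\[
H:=F_0E(t_*)^{-1}=\begin{pmatrix}1&0\\\varpi&1\end{pmatrix}\begin{pmatrix}\mu&0\\0&\mu^{-1}\end{pmatrix}\begin{pmatrix}1&\phi\\0&1\end{pmatrix}.
\]
Then
\[
\dot\mu/\mu=L_{11}+L_{12}\varpi,\qquad\frac{\dd}{\dd t}(\mu^2\varpi)=\mu^2(L_{21}+L_{12}\varpi^2),\qquad\dot\phi=L_{12}\mu^{-2}.
\]
At time $t_*$ we use Lemma \ref{before}, noting that $\varpi=\phi=0$ when $L$ is diagonal. By (V2), the quotients $\mu(t)/\mu(t')$ and $\lambda(t)/\lambda(t')$ agree up to a constant and a power $o$. Integrating \eqref{history}, we find
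\begin{equation}\label{ldu}
|\phi|+\rho^{-\beta}|\Delta\phi|\le C\hat w\lambda^o,\qquad|\varpi|+\rho^{-\beta}\big(|\Delta\varpi|+|\Delta\log\mu|\big)\le C\hat w\lambda^\gamma\le C_B\kappa .
\end{equation}

After the turning time, only the first lamination is relevant. Put $\varrho(y_1)=\eta^{-1}\av{\Pi_{22}(t_*)}_1=1+\theta+O(1/\eta)$. We replace $\av\sigma_1$ by $\eta\varrho\,F_1e_2\otimes F_1e_2$. Then \eqref{lam} reduces to
\begin{equation}\label{trunc}
\sigma^{\rm tr}=\delta S\varrho\,\mathbf b\otimes\mathbf b,\qquad\mathbf b=He_2+g\bt,\qquad\bt=H(1,1),\qquad\dot g=-\delta S|\bt|^{-4}[\varrho\,\mathbf b\cdot\bt]_1,
\end{equation}
with $g(t_*)=g_1(t_*)$. This equation for $g$ is linear. Its coefficients are $O(\delta S\mu^{-2})$, and $\int_t^0S\mu^{-2}\le C\mu(t)^{-2}$. Therefore
\begin{equation}\label{W}
|g|\le C\delta|\vartheta|,\qquad g=-\vartheta W(t)\cos y_1+O(\delta\vartheta^2),\qquad|W(t)-W(0)|\le C\delta\mu^{-2}.
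\end{equation}
We have $He_2\cdot\bt=\mu^{-2}+O(|\phi|\mu^2+|\varpi|)$, and $\mu\sim1$ during a time $1/S$ after $t_*$. Together with Lemma \ref{before}, this gives $W(0)\sim\delta$. If $|\vartheta|\le\bar\vartheta$ and $|\Delta\vartheta|\le\rho^\beta\bar\vartheta$, then Lemma \ref{before}, \eqref{ldu} and \eqref{trunc} also give
\begin{equation}\label{diffg}
|\Delta g|+\delta|\Delta[\varrho]_1|\le C\delta\rho^\beta\bar\vartheta,\qquad|\Delta\av\varrho_0|\le C\rho^\beta(\bar\vartheta^2+\hat w\lambda^o),\qquad|\Delta W|\le C\delta\rho^\beta\hat w\lambda^o .
\end{equation}

\subsection{The choice of the layers}
For $1\le j\le(R_1+2\Lambda)/\kappa$, consider the particle that reaches $e^{-j}(1,1)$ at time $0$. Denote its quantities by $\mu_j,W_j$; they do not depend on $\vartheta$. Put $\zeta_j(t)=\log(\mu_j(0)/\mu_j(t))$. Put $m_j=Se^{\kappa j}$ if $\kappa j\le R_1$, and $m_j=S_+/\Lambda$ otherwise.

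We claim that there is a function $\mathsf f_j$ such that
\begin{equation}\label{fj}
f(\kappa j,t)=m_je^{-2\zeta_j(t)}\,\mathsf f_j(\zeta_j(t))\qquad(t\ge t_*).
\end{equation}
If $\kappa j\le R_1+\Lambda$, the function $\zeta_j$ is monotone by (V2), and \eqref{fj} defines $\mathsf f_j$. For the remaining $j$, $\zeta_j$ is monotone where $S_+|t|\ge B+1$, and it grows by at least $2B-2$ between $S_+|t|=B+1$ and $S_+|t|=3B$. Since $|\zeta_j|\le B+C$ for $S_+|t|\le B+1$, and the growth is faster when $\zeta_j(-B/S_+)$ is larger, its largest value on $S_+|t|\le3B$ is taken at $3B$. As $\chi_2$ is constant on $[0,3B]$, the claim holds in this case too.

We extend the $\mathsf f_j$ to the left by a fixed rule, with compact support. For $\kappa j\le R_1$ they have uniformly bounded supports and Lipschitz norms, because $|\dot\zeta_j|\sim m_j$ where $f\neq0$. For the other $j$ the same holds with bounds $C_B$. We apply Lemma \ref{patterns} to these two compact families. For the first one the precision is small in terms of $\delta$, and for the second one it is small in terms of $B$. We obtain functions $A_j$ and define, with $x=X(0,z)$,
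\begin{equation}\label{theta}
\vartheta(z)=\sum_j\vartheta_jA_j(\varphi)\,\psi(e^{2j}x_1x_2),\qquad\tfrac12\delta S\,\vartheta_j^2W_j(0)^2\mu_j(0)^2=\kappa m_j .
\end{equation}
The supports of the terms are disjoint. We call them \emph{layers}.

By \eqref{ldu} and \eqref{diffg}, on a given layer $\mu$ and $W(0)$ agree with $\mu_j$ and $W_j(0)$ up to a relative error $O(C_B\kappa)$. Following particles from time $t\ge t_*$ to time $0$, we see that we may take $\bar\vartheta$ such that
\begin{equation}\label{thetabar}
\delta^3S\mu^2\bar\vartheta^2\le C_2\kappa Se^{\bar R}e^{-(2-o)\zeta}e^{\min(R,0)}\le\frac{CC_2}{C_1}\,we^{-\gamma\zeta/4}.
\end{equation}
The second inequality follows from \eqref{model}. The constant $C_2$ depends only on the first family of functions $A_j$. Indeed, the second family carries the factor $1/\Lambda$, and $\Lambda$ is chosen after it. By \eqref{model} and \eqref{thetabar}, for $B$ large and all $t\ge t_\flat$,
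\begin{equation}\label{thetasmall}
\bar\vartheta^2\le C\delta^{-3}\lambda_*^{-\gamma/4}\hat w\lambda^o\le\hat w\lambda^o .
\end{equation}
In particular $|\vartheta|\le C_B\sqrt\kappa$. The claims on the support and on the Lipschitz norm of $\vartheta$ follow from $\int\Aa\le30\log S_+$.

\begin{lemma}\label{rest}
For $t\ge t_*$ we have $|\sigma|\le\Aa$ and $|\av\sigma_0-\av{\sigma^{\rm tr}}_0|\le S_-^C\mu^2$. The first bound holds for any $\mathsf c$ if $\vartheta=0$.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma'+\sigma''$ with $\sigma'=\Pi_{22}(t_*,y)\,\bt_2\otimes\bt_2$. At time $t_*$, Lemma \ref{before} gives $|\sigma''|\le C\eta$. We bootstrap $|\sigma''|\le S_-^{K}\mu^2$, for a large absolute constant $K$. By \eqref{model} we have $S_-^{2K}\int\mu^2\dd t\le S^{-1/4}$.

The equation for $g_1$ is \eqref{trunc} with an error $O(S_-^K)$. Hence
\[
|g_1-g|\le C_BS_-^K/S,\qquad\int|\Gamma_1|\,\dd t\le C .
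\]
By \eqref{ldu}, \eqref{thetabar} and \eqref{model}, we have $|\sigma'|\le C(\delta S\mu^{-2}+w)$ up to a term with negligible integral. So $\int|\sigma'|\le C$.

The tensor $\sigma'$ has no shear component on the second lamination, so $|\Gamma_2|\le C\sup_y|\sigma''|$. The propagator of $L+\Gamma_1+\Gamma_2$ from $t'$ to $t$ therefore has norm at most $C_B\mu(t)/\mu(t')$. Since $|\bt_2|\sim|\bt_3|$ at time $t_*$, it follows that $|\bt_2|/|\bt_3|\le C_B\mu^2$. Since $|\det(\bt_2,\bt_3)|\le\varepsilon$, we obtain
\[
|\Gamma_3|\le C\sup_y|\sigma''|+C_B\eta\mu^2 .
\]
Finally, $\sigma''$ solves the linear equation of $\sigma$ with a source bounded by $C(|\Gamma_2|+|\Gamma_3|+a)|\sigma'|+a$. Gronwall's lemma gives $|\sigma''|\le C_B\eta\mu^2$, which closes the bootstrap. Both claims follow.
\end{proof}

\subsection{Proof of Proposition \ref{averaged}}
Let $\tilde v=\mathcal S\bar\sigma$. We verify the four conditions.

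\smallskip\noindent\emph{Step 1: the times $t\le t_\flat$.} We compare with the reference solution, in which we take the first direction to be $e_1$. By \eqref{affine} it has $\Gamma_1=0$, so it solves the closed system for $Z$. At time $t_\flat$ the only discrepancy is the angle of $\bt_1$, which is $\lambda(t_\flat)^{-2}\le S^{-1+2/\sqrt q}$. Solving \eqref{crude} backward and using (V3), we get $\Aa|\Delta Z|\le Cw_0$. We insert this into
\[
|\Delta\dot\sigma|\le C\Aa|\Delta\sigma|+C|\sigma|\big(|\Delta L|+\Aa|\Delta Z|\big),\qquad|\sigma|\le C|t|^{-1+1/q}.
\]
The definition of $w_0$ then gives
\begin{equation}\label{early}
|\sigma-\sigma^\rf|\le\frac{Cw_0}{K_1\log S}.
\end{equation}
With Lemmas \ref{before} and \ref{rest}, we now know that $|\sigma|\le\Aa$ at all times.

\smallskip\noindent\emph{Step 2: conditions (V4) and (V3).} As a function of the present position, $\vartheta$ satisfies $[\vartheta]_{1/2}\le S_+^C\av x^{-1/2}$. Along the flow, $\rho$ and $\av x$ change by factors at most $\exp(C|\int\Aa|)$. Thus \eqref{crude} and (V4) give
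\begin{equation}\label{strong}
[\bar\sigma]_{1/2}\le\big(S_+^C+CK_0^{-1}M(t)\big)\av x^{-1/2},
\end{equation}
with absolute constants. For large $K_0$, Lemma \ref{stokes} yields (V4) for $\tilde v$. For $t\le t_\flat$, the mean $\av{\sigma^\rf}_0$ is independent of $x$. We apply the last estimate of Lemma \ref{stokes} to \eqref{early}. The logarithm is at most $CK_0q\kappa^{-1}\log S$, and (V3) follows after enlarging $K_1$ by a constant factor.

\smallskip\noindent\emph{Step 3: the times $t_\flat\le t\le t_*$.} Lemma \ref{before}, \eqref{history} and \eqref{thetasmall} give
\[
[\bar\sigma]_\beta\le C\delta r\lambda^{-2-3\gamma/2}(\hat w\lambda^o+\bar\vartheta^2)\le C\delta w .
\]
This proves (V1). By \eqref{model} we have $\kappa^{-1}\int\hat w\,\dd R\le CC_1e^{-\gamma B/2}$, the integral being taken over $R\le R_1+2\Lambda$. Hence Lemma \ref{stokes} gives (V2) when $B$ is large.

\smallskip\noindent\emph{Step 4: condition (V1) for $t\ge t_*$.} Put $\mathbf e=(1,\varpi)$ and $\tilde g=\phi+(1+\phi)g$. Then $\mathbf b=\tilde g\mu\,\mathbf e+(1+g)\mu^{-1}e_2$, so that $\av{\sigma^{\rm tr}}_0=\sigma^a+\sigma^b+\sigma^c$ with
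\begin{align*}
\sigma^a&=\delta S\big\{\av{\varrho(1+g)^2}_0\,\mu^{-2}e_2\otimes e_2+\av{\varrho(1+g)\tilde g}_0(\mathbf e\otimes e_2+e_2\otimes\mathbf e)\big\},\\
\sigma^b&=\delta S\mu^2\big\{\phi^2\av\varrho_0+2\phi(1+\phi)\av{\varrho g}_0\big\}\,\mathbf e\otimes\mathbf e,\\
\sigma^c&=\delta S\mu^2(1+\phi)^2\av{\varrho g^2}_0\,\mathbf e\otimes\mathbf e .
\end{align*}
Since $g$ has mean zero, $\av{\varrho g}_0=\av{[\varrho]_1g}_0$ is quadratic in $\vartheta$. Hence \eqref{ldu}, \eqref{diffg}, \eqref{thetabar} and \eqref{thetasmall} give
\begin{gather*}
[\sigma^a]_\beta\le C\delta S\hat w\lambda^o\le C\delta w,\qquad|\sigma^c|+[\sigma^c]_\beta\le\frac{CC_2}{C_1}\,we^{-\gamma\zeta/4},\\
|\sigma^b|+[\sigma^b]_\beta\le CS\hat w^2\lambda^{2+o}\le C_B\hat w\lambda^{\gamma/3+o}w\le C_B\kappa w .
\end{gather*}
In the last line we used the second inequality of \eqref{model}.

Again by \eqref{model}, $w\ge C_B^{-1}\kappa S^{1/2}\lambda^2e^{\min(R,0)}$. So, for any fixed absolute constant $K$, Lemma \ref{rest} gives
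\[
|\bar\sigma-\av{\sigma^{\rm tr}}_0|\le S^{-1/3}w\qquad\text{for }|x|\le S_+^K .
\]
If moreover $\rho\ge S_+^{-K}$, this error is at most $\rho^\beta S^{-1/4}w$, provided $Kq\beta\le1/12$. If $\rho\le S_+^{-K}$ or $|x|\ge S_+^K$, then \eqref{strong} gives $|\Delta\bar\sigma|\le\rho^\beta S^{-1}w$, provided $K$ is large. Altogether
\[
[\bar\sigma]_\beta\le\big(C\delta+CC_2/C_1+C_B\kappa+2S^{-1/4}\big)w,
\]
and Lemma \ref{stokes} gives (V1).

\smallskip\noindent\emph{Step 5: condition (V2) for $t\ge t_*$.} We use \eqref{centre}, where $w\le C_1\kappa r$. The contribution of $\sigma^a$ is at most
\[
C\kappa^{-1}\int S\hat w\lambda_*^o\,\dd R\le CC_1e^{-\gamma B/4}S .
\]
By \eqref{sum}, the term $\sigma^b$ and the error of Lemma \ref{rest} contribute at most $C_B\Lambda(\kappa+S^{-1/4})r$. By \eqref{W}, we may replace $\sigma^c$ with
\[
\tfrac12\delta S\mu^2\vartheta^2W(t)^2\,e_1\otimes e_1
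\]
at the cost $C_B\Lambda\sqrt\kappa\,r$. This tensor is $O(w)$, it vanishes at infinity, and it is a sum over the layers. We first consider the layers with $\kappa j\le R_1$.

At time $t$, the layer $j$ lies in an annulus of logarithmic width $O(1+\zeta_j)$, and its stress is $O(\kappa m_je^{-2\zeta_j})$. The constants here depend on the functions $A_j$. By \eqref{model} and \eqref{sum}, the layers with $\zeta_j\ge\zeta_0$ contribute at most $\delta r/10$ in total, if $\zeta_0$ is large. The same is true of their contribution to $\Omega$. This choice of $\zeta_0$ is independent of $B$.

Let now $\zeta_j\le\zeta_0$. By \eqref{history}, the flow from time $t$ to time $0$ acts on the layer as $\diag(e^{\zeta_j},e^{-\zeta_j})$, up to a relative error $O(C_B\kappa)$. Moreover $W(t)/W(0)=1+O(e^{-B/4})$ by \eqref{W} and \eqref{model}. By \eqref{theta}, the integral of this layer against $\mathcal K$ is therefore
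\[
\kappa m_j\big\{\mathcal G_{A_j}(\zeta_j)+\varepsilon'e^{-2\zeta_j}\big\},
\]
where $\varepsilon'$ is as small as we wish when $B$ is large and $\kappa$ is small. By Lemma \ref{patterns} and \eqref{fj}, this equals $\kappa f(\kappa j,t)$ up to a small multiple of $\kappa m_je^{-2\zeta_j}$. By \eqref{model} and \eqref{sum}, these errors add up to at most $\delta r/10$.

The layers with $\kappa j>R_1$ are treated in the same way, with $\zeta_0$ and the precision depending on $B$. Their total amplitude $\sum\kappa m_j\le3S_+$ does not depend on $\Lambda$. For them, $W(t)/W(0)=1+O(1/S)$ when $\zeta_j\le\zeta_0$.

The layers cut by the circle $|y|=|x|+d$ cost $C_B\kappa r$. So does the passage from the Riemann sum to $\Omega(R(x),t)$. This proves (V2).

\smallskip\noindent\emph{Step 6: the fixed point.} Along trajectories, $\bar\sigma$ is Lipschitz in time. With \eqref{strong} and Lemma \ref{stokes}, this shows that $\nabla\tilde v$ is bounded in $C^{1/4}_{t,x}$ by $S_+^{C/\kappa}$. All our choices depend continuously on $v$. The Schauder--Tychonoff theorem gives a fixed point. \qed

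\section{From the averaged problem to exact solutions}\label{sec:real}

\noindent We put $N=N_n=S_+^P$.

\begin{prop}\label{step}
Let $(u_n,\sigma_n)$ be a smooth symmetric solution of \eqref{OB} on $[-T,0]$ with an $n$-admissible history. Assume that
\begin{equation}\label{ind}
\mathcal N(u_n,\sigma_n)\le N,\qquad T\|u_n\|_\infty^2\le C_B,\qquad\|\nabla u_n\|_\infty+\|\sigma_n\|_\infty\le C\sum_{k\le n}\Aa_k .
\end{equation}
Then there is a smooth symmetric solution $(u_{n+1},\sigma_{n+1})$ on $[-T,0]$ with the following properties, in which $C$ and $c$ are absolute.
\begin{itemize}
\item[(i)] $\nabla u_{n+1}(t,0)=(\omega+\Omega(\infty,t)+e_n(t))J$. The error $|e_n|$ is at most $2\delta r(R_1,t)$ on $[t_*,0]$, at most $2\delta r\lambda^{-2-\gamma}$ on $[t_\flat,t_*)$, and at most $S^{-1/2}$ before.
\item[(ii)] $\mathcal N(u_{n+1},\sigma_{n+1})\le N^C$. The supremum norms of $\nabla u$ and $\sigma$ increase by at most $C\Aa_n$, and that of $u$ by at most $N^{-c}$. For $n\ge2$ and $t\le t_\flat$, the first increase is at most $S_1S_-^{-1/5}\exp(C\int_{-T}^t\Aa)$.
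\item[(iii)] The data are modified only in $|x|\le1/N$. For $n\ge2$, the modifications of $\nabla u$ and $\sigma$ are at most $CS_1S_-^{-1/5}$, and $\sigma_{n+1}(-T)\ge(1-CS_-^{-1/5})\sigma_n(-T)$ as long as $\sigma_n(-T)\ge I/(4S_1)$. At the origin, $\sigma$ changes by at most $S^{-1/2}$. For $n=1$ the tensor increases, and it is unchanged at the origin.
\end{itemize}
\end{prop}
\begin{proof}
We write $f\simeq g$ if $|f-g|\le S_+^KN^{-c}$, where $c>0$ is absolute and $K$ is independent of $P$ and $n$. In the estimates of derivatives we omit the factors $S_+^K$. By \eqref{crude}, these account for every amplification along trajectories. The exponent $p$ will be a large absolute constant.

\smallskip\noindent\emph{Step 1: regularization.} Take $v$ and $\vartheta$ from Proposition \ref{averaged}. We mollify $\vartheta$ in $z$, and the stream function of $v$ in $(t,x)$, at the scale $1/N$. We also cut off the stream function at the radius $N$. Let $v^0$ be the resulting symmetric field, and $X^0$ the flow of $\omega Jx+v^0$. From now on we solve \eqref{lam} along $X^0$, and we denote the mean stress by $\bar\sigma^0[\mathsf c]$. By (V4) and \eqref{crude},
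\[
\nabla v^0\simeq\nabla v,\qquad\bar\sigma^0[1]\simeq\bar\sigma .
\]
Both differences decay like $|x|^{-1/2}$. Hence $\Div(\nabla v^0+(\nabla v^0)^T+\bar\sigma^0[1])$ is a gradient, up to the divergence of a tensor whose $L^p$ norm is $\simeq0$.

\smallskip\noindent\emph{Step 2: localization.} Let $\chi$ be an even cut-off, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take $\mathsf c(z)=\mathsf c_1\mathsf c_2\mathsf c_3$, where
\[
\mathsf c_1=\chi(z_1/N^3)\chi(z_2/N^4),\qquad\mathsf c_2=1-\chi(N^2z_2),\qquad\mathsf c_3=1-\chi(N^3z_1).
\]
Then $\mathsf c=1$ on the support of $\vartheta$. Consider the three differences
\[
\bar\sigma^0[\mathsf c_1]-\bar\sigma^0[1],\qquad\bar\sigma^0[\mathsf c_1\mathsf c_2]-\bar\sigma^0[\mathsf c_1],\qquad\bar\sigma^0[\mathsf c]-\bar\sigma^0[\mathsf c_1\mathsf c_2].
\]
After subtracting a function of time from the first one, each is supported in a strip around an axis. If $l$ is the width of the strip, the difference varies along the axis only on the scale $Nl$. The first difference is diagonal, because $v^0$ and $\vartheta$ vanish on the trajectories with $\mathsf c_1\ne1$. The other two are $\simeq$ diagonal, because $\vartheta=0$ and $L$ is diagonal on the axes.

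Up to a pressure, we are thus left with tensors of the form $k(x)\,e_1\otimes e_1$, when the axis is that of $x_1$. Put
\[
\Phi=\chi\big(x_2/(l\sqrt N)\big)\int_{-\infty}^{x_2}\int_{-\infty}^{x_2'}k .
\]
Then $\cof\nabla^2\Phi$ is divergence-free and $\simeq k\,e_1\otimes e_1$. All supports have measure at most $N^C$. So the conclusion of Step 1 holds for $\bar\sigma^0[\mathsf c]$ if $p$ is large.

\smallskip\noindent\emph{Step 3: laminates.} We reparametrize $y_2$ by the primitive of $1+\theta h$, so that all means become Lebesgue means. Put $l_i=N^{-3-i}$ and $y_i(z)=\st_i^\perp\cdot z/l_i$. Each $g_i$ has mean zero in $y_i$. Let $\Psi_i$ be its periodic second primitive in $y_i$ with mean zero.

Use the unimodular coordinates $z=z'\st_i+z''\st_i^\perp/|\st_i|^2$. Let $\mathsf S_i=l_i^2\Psi_i(t,z,y_1(z),\dots,y_i(z))$. We define an area-preserving map $Y_i(t):(z',z'')\mapsto(Z',Z'')$ by
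\[
Z'=z'+\partial_2\mathsf S_i(Z',z''),\qquad Z''=z''-\partial_1\mathsf S_i(Z',z'').
\]
Since $\partial_1$ does not act on $y_i$, we have $\partial_1\partial_2\mathsf S_i\simeq0$. Hence $Y_i$ is a diffeomorphism, it moves points by $O(l_i)$, and it preserves the phases $y_1,\dots,y_i$ up to errors $\simeq0$. Furthermore
\[
\nabla Y_i\simeq I+g_i\,\st_i\otimes\st_i^\perp,\qquad\partial_t\nabla Y_i\simeq\dot g_i\,\st_i\otimes\st_i^\perp .
\]
The two values of $\st_3$ cause no difficulty, because $g_3=0$ where $m=0$. All $g_i$ vanish where $\mathsf c=0$. So the maps $Y_i$ are the identity near the axes and at infinity, and we extend them by symmetry.

Let $\omega Jx+v^{\rm ap}$ be the velocity of $X^{\rm ap}=X^0\circ Y_1\circ Y_2\circ Y_3$, and put $\sigma^{\rm lam}(t,X^{\rm ap}(t,z))=\sigma(t,z,y(z))$. By the chain rule, $\omega J+\nabla v^{\rm ap}\simeq\hat L$ along $X^{\rm ap}$. Therefore
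\[
\nabla v^{\rm ap}+(\nabla v^{\rm ap})^T+\sigma^{\rm lam}\simeq\nabla v^0+(\nabla v^0)^T+\bar\sigma^0[\mathsf c]+\sum_i\big(\Gamma_i+\Gamma_i^T+[\sigma]_i\big).
\]
By the second line of \eqref{lam}, the $i$-th term of the sum has the form $\pre_iI+k_i\,\bt_i\otimes\bt_i$, where $k_i$ has mean zero in $y_i$. Put
\[
\Phi_i=\big(l_i^2\partial_{y_i}^{-2}k_i\big)\circ(X^0\circ Y_1\circ\dots\circ Y_{i-1})^{-1}.
\]
The map in parentheses is smooth at the scale $Nl_i$. Hence $\cof\nabla^2\Phi_i\simeq k_i\,\bt_i\otimes\bt_i$. So the divergence of the left-hand side is again a gradient, up to the divergence of a tensor whose $L^p$ norm is $\simeq0$.

The stream function $\psi^{\rm ap}$ of $v^{\rm ap}$ and the tensor $\sigma^{\rm lam}-\sigma_\circ$ are supported in $|x|\le N^5$. The functions $\partial_t\psi^{\rm ap}$, $\nabla^2v^{\rm ap}$, $\partial_t\nabla v^{\rm ap}$ and $\nabla\sigma^{\rm lam}$ are bounded by $N^{20}$.

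\smallskip\noindent\emph{Step 4: correction.} Let $\ell=N^{-200}$ and $u^{\rm ap}=u_n+\ell\,v^{\rm ap}(t,x/\ell)$. Let $\sigma^{\rm ap}$ solve the stress equation with this velocity and with the initial value $\sigma_n+(\sigma^{\rm lam}-\sigma_\circ)(x/\ell)$. Trajectories that start outside $|x|\le\ell N^6$ are unchanged. For $|x|\le\ell N^7$, \eqref{ind} gives
\[
|\nabla u_n-\omega J|+|\sigma_n-\sigma_\circ|\le N^{-90}.
\]
Hence the rescaled trajectories stay within $N^{-80}$ of those of $X^{\rm ap}$, and
\[
\sigma^{\rm ap}\simeq\sigma_n+(\sigma^{\rm lam}-\sigma_\circ)(x/\ell).
\]
The new inertial terms are the divergence of a compactly supported tensor of size $\ell^2N^{30}$. Thus $(u^{\rm ap},\sigma^{\rm ap})$ solves \eqref{OB} with a force $\Div\mathcal R$, where $\|\mathcal R\|_{L^p}\le N^{-c}$ for large $P$. Moreover $\mathcal N(u^{\rm ap},\sigma^{\rm ap})\le N^C$. Here $c$ and $C$ are absolute.

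We apply Lemma \ref{stability} with the majorant $C\sum_{k\le n}\Aa_k$, whose integral is $O(\log S_+)$. We first fix $p$ so that $\mathcal N^{C/p}\le N^{c/8}$. We then fix $P$ so that $\mathcal E\le N^{c/8}$. The exact solution is within $N^{-c/4}$ of the approximate one along trajectories, and in particular at the origin.

Property (i) now follows from (V2) and (V3), because $Y_i$ is the identity near the origin. Property (ii) follows from $|\sigma|\le\Aa$ and $|\Gamma_i|\le2\sup_y|\sigma-\sigma_\circ|$. For its last claim we use \eqref{early}, together with the bound $|\sigma^\rf-\sigma_\circ|\le C\epsilon S_1\exp(C\int_{-T}^t\Aa)$ given by \eqref{crude}. Property (iii) follows from \eqref{early} at $t=-T$, from the definition of the reference solution, and from $\mathsf c=0$ at the origin.
\end{proof}

\section{Blow-up in finite time}\label{sec:end}

\subsection{The first solution}
The Taylor--Green field with stream function $D^2\sin(x_1/D)\sin(x_2/D)e^{-2t/D^2}$ solves the Navier--Stokes equations. If $D$ is large, its gradient at the origin is as close to $J$ as we wish on $[-B,0]$, for a suitable sign convention. We cut off the stream function at a radius $D'\gg D$. Up to a gradient, the resulting error force is $O(1/D')$ with all its derivatives, and it lives on a set of area $O(D'^2)$. So it tends to zero in $W^{k,4}$ as $D'\to\infty$. By the usual perturbation estimate, there is a symmetric $U_0\in C_c^\infty$ whose Navier--Stokes evolution from time $-B$ has strain at the origin in $[\frac9{10},\frac{11}{10}]$ on $[-B,0]$.

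Put $s(-T)=-\frac12(1-\frac3{2q})\log S_1$, and take the data
\[
u_1(-T)=\sqrt{S_1}\,U_0(\sqrt{S_1}x),\qquad\sigma_1(-T)=I+\chi(\sqrt{S_1}|x|)\big(E(-T)^2-I\big).
\]
In the variables $(S_1t,\sqrt{S_1}x)$, the stress is divided by $S_1$, so it tends to zero in every smooth norm as $S_1\to\infty$. By continuous dependence, the solution is smooth on $[-T,0]$ for large $S_1$. It has a $1$-admissible history and satisfies \eqref{ind}.

\subsection{The induction}
We apply Proposition \ref{step} and then exchange the two axes. Part (ii) gives \eqref{ind} at the level $n+1$, because $N_{n+1}=N_n^q$ and $q$ is large. It remains to check admissibility. We have
\begin{equation}\label{rec}
\omega_{n+1}=-\big(\omega_n+\Omega_n(\infty,t)+e_n\big),\qquad\Omega_n(\infty,t)=\frac1{|t|}\int_{S|t|}^{S_+|t|/(5B)}\chi_0+S_+(\chi_1-\chi_2)(S_+|t|).
\end{equation}

\noindent\emph{Condition (H2).} For $S_+|t|\le5B$, the sum of $\omega_n$, $e_n$ and the integral term is positive and comparable to $S_+/B$. Hence
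\[
\omega_{n+1}/S_+=(\chi_2-\chi_1)(S_+|t|)+O(1/B).
\]
The function $\chi_2-\chi_1$ equals $1$ on $[0,B]$, lies in $[-1,1]$ on $[B,B+1]$, is at most $-1$ on $[B+1,4B]$, and is nonpositive afterwards. This proves (H2) for $S_+|t|\le5B$. It also shows that $s_{n+1}$ exceeds its value at the new turning time by at least $2B$ when $S_+|t|\ge4B$.

For $5B/S_+\le|t|\le B/S$ we use $\chi_0\le\frac23$ and $\omega_n\ge\frac34S$. They give $-\omega_{n+1}\ge(\xi-2\delta)/|t|$. Since $(2-\gamma)(\xi-2\delta)>1$, the last inequality of (H2) follows by integration.

\smallskip\noindent\emph{Condition (H1).} We iterate \eqref{rec} down to $\omega_1$. The integral $\int_{-T}^t\Omega_k$ vanishes for $|t|\ge1/S_k$. For later times it equals
\[
\xi\log\frac{\min(1/|t|,S_{k+1})}{S_k}+O(C_B).
\]
With alternating signs, these terms reproduce $s^\star$, by our choice of $\xi$. By part (i) of Proposition \ref{step}, $\int_{-T}^t|e_k|$ is at most $S_k^{-1/2}$ before the $k$-th time $t_\flat$. Afterwards it is at most $C\delta\log\min(1/|t|,S_{k+1})+C_B$. The numbers $\log S_k$ grow geometrically. Hence
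\[
|s_{n+1}-s^\star|\le C\delta\log(1/|t|)+C_B\log\log(1/|t|)\le q^{-3}\log(1/|t|).
\]
The same representation gives $|\omega_{n+1}|\le\Aa_{n+1}/2$. Indeed, $|\Omega_k|\le C_BS_{k+1}$, and each $\Omega_k$ is of size $\xi/|t|$ only on its own range $5B/S_{k+1}\le|t|\le1/S_k$.

Finally $\dot\Sigma=-a\Sigma+aE^{-2}$. By part (iii), $\Sigma(-T)$ stays within $O(1/S_1)$ of $I$ throughout the induction. So \eqref{soft} gives $\frac12I\le\Sigma\le2I$.

\subsection{Passage to the limit}
We return to fixed axes. For $n\ge2$, the $n$-th modification of $(\nabla u,\sigma)$ at time $-T$ is at most $CS_1S_{n-1}^{-1/5}$ in $L^\infty$. It is at most $S_{n-1}^{Cq^2P}$ in $C^{1/2}$. By interpolation, the data converge in $C^{1,\alpha}\times C^\alpha$ for $\alpha=c/(q^2P)$. The supports of the modifications shrink to the origin. Hence the limit $(u_0,\sigma_0-I)$ is compactly supported and smooth outside the origin. By part (iii), $\sigma_0\ge I/(4S_1)$.

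Fix $t_0<0$. The integrals $\int_{-T}^{t_0}\Aa_n$ are bounded uniformly in $n$, and $t_0$ precedes the $n$-th time $t_\flat$ for all large $n$. By part (ii), the supremum norms of $u_n$, $\nabla u_n$ and $\sigma_n$ are therefore bounded on $[-T,t_0]$, uniformly in $n$. The standard estimates for the heat and transport equations then give uniform bounds for $(u_n,\sigma_n-I)$ in $(C^{1,\alpha}\cap L^2)\times(C^\alpha\cap L^2)$.

By the Arzel\`a--Ascoli theorem, a subsequence of $(u_n,\nabla u_n,\sigma_n)$ converges locally uniformly on $[-T,0)\times\RR^2$. The limit $(u,\sigma)$ solves \eqref{OB} in the class of Theorem \ref{main}. It is unique in this class, by the $L^p$ estimate in the proof of Lemma \ref{stability} with $\mathcal R=0$, or by \cite{Co}.

At the time $t=-B/S_k$, condition (H1) gives $|\sigma_n(t,0)|\ge\frac12e^{2|s|}\ge|t|^{-1+2/q}$ for all $n\ge k$. This bound passes to the limit. Since $\sigma(t,0)$ is unbounded, the stress equation at the origin shows that $\int_{-T}^0|\nabla u(t,0)|\,\dd t=\infty$. We take $q>3/\varepsilon_0$, undo the scaling and translate the time. This concludes the proof of Theorem \ref{main}. \qed

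\end{document}
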